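\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\divr}{div}
\DeclareMathOperator{\Mx}{Mx}
\numberwithin{equation}{section}

\begin{document}
\title[The optimal bilipschitz exponent along geodesics]{On the optimal bilipschitz exponent for balls along geodesics in manifolds with lower Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider two balls of equal radius, centered at distance $\eps$ from each other in the interior of a minimizing geodesic of an $n$-manifold with Ricci curvature bounded below. We show that for $n\ge5$ they become $(1+C\eps^{2/(n+3)})$-bilipschitz once a fraction $C\eps^{2/(n+3)}$ of each is removed, and that this exponent is optimal. For $n=4$ the critical exponent is $2/7$. This gives the sharp form of a theorem of Kapovitch and Li.
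\end{abstract}
\maketitle

\section{Introduction}
This paper determines how fast the bilipschitz geometry of balls, taken up to sets of small volume, can change along a minimizing geodesic. The main estimate is the following.

\begin{thm}\label{main}
Let $H\in\R$, $0<\delta<1/3$, and let $N>4$ be real. There is $C=C(N,\delta,H)$ with the following property. Let $M^n$ be complete, with $n\le N$ and $\Ric\ge(n-1)H$, and let $\gamma\colon[0,1]\to M$ be a unit speed minimizing geodesic. For all $t_1,t_2\in(\delta,1-\delta)$ and $0<r\le1$ there are sets $\mathcal C_i\subset B_r(\gamma(t_i))$ and a bijection $F\colon\mathcal C_1\to\mathcal C_2$ such that
\[
\frac{\vol\mathcal C_i}{\vol B_r(\gamma(t_i))}\ge1-C|t_1-t_2|^{\frac2{N+3}},\qquad
\left|\frac{d(Fx,Fy)}{d(x,y)}-1\right|\le C|t_1-t_2|^{\frac2{N+3}}
\]
for all $x\ne y$ in $\mathcal C_1$.
\end{thm}

For $n\ge5$ one can take $N=n$, and then only the constant can be improved.

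\begin{thm}\label{sharp}
Let $n\ge4$ and $H<0$. There is $c>0$ such that for all small $\eps>0$ and all $r_0>0$ there are a complete $M^n$ with $\Ric\ge(n-1)H$, a unit speed minimizing geodesic $\gamma\colon[0,1]\to M$, and $r<r_0$ with the following property. No subset of $B_r(\gamma(\frac12+\eps))$ of relative volume at least $1-c\eps^{2/(n+3)}$ admits a $(1+c\eps^{2/(n+3)})$-bilipschitz embedding into $B_r(\gamma(\frac12))$.
\end{thm}

Colding and Naber \cite{CN} proved that the balls $B_r(\gamma(t))$ vary H\"older continuously in the scale invariant Gromov--Hausdorff distance, and Deng \cite{De} extended this to RCD spaces. The bilipschitz statement is due to Kapovitch and Li \cite[Theorem 1.1]{KL}, with an unspecified exponent $\alpha(n)>0$. Their proof gives at most $1/(4n)$. Related estimates for flows on RCD spaces are in \cite{BDS}. By Theorems \ref{main} and \ref{sharp}, the supremum of the admissible exponents in the theorem of Kapovitch and Li is
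\[
\frac2{n+3}\qquad\text{for every }n\ge4.
\]

The sets $\mathcal C_i$ may be taken compact. Passing to Hausdorff limits and applying the Arzel\`a--Ascoli theorem, as in \cite[Corollary 1.2]{KL}, gives the following.

\begin{cor}
Let $\gamma\colon[0,1]\to X$ be a unit speed limit geodesic in a measured limit of manifolds as in Theorem \ref{main}, and let $t_1,t_2\in(\delta,1-\delta)$. Consider measured tangent cones at $\gamma(t_1)$ and $\gamma(t_2)$ arising from the same rescalings. Their closed unit balls contain subsets of relative measure at least $1-C|t_1-t_2|^{2/(N+3)}$ which are $(1+C|t_1-t_2|^{2/(N+3)})$-bilipschitz equivalent.
\end{cor}

For $n\le4$, Theorem \ref{main} gives every exponent below $2/7$. Our method does not settle the remaining cases.

\begin{quest}
Is the exponent $2/7$ attained for $n=4$? What is the optimal exponent for $n\le3$?
\end{quest}

\subsection{Idea of the proof of Theorem \ref{main}}
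As in \cite{KL}, $F$ is the gradient flow of the Colding--Naber parabolic approximation $h$ of a distance function, run for time $\eps=|t_1-t_2|$. Its infinitesimal distortion $g$ has size $\sqrt\eps$ in $L^2$. The difficulty is to control \emph{every} pair $x,y$ in a large set.

To obtain distortion $\rho^2$ it suffices to find one point $z$, of relative excess $\rho^2$ with respect to $x,y$, such that the pairs $x,z$ and $y,z$ are well behaved. Points of such small excess fill a fraction at least $\rho^{N-1}$ of a ball, up to a constant. We bound the measure of bad pairs by a version of the segment inequality which gains integrability. We gain one further dimension because $g$ and the set of bad points $z$ are both almost invariant under the flow. A Littlewood--Paley decomposition sums the exceptional sets over all scales without loss.

The examples contain a weak lens of relative size $\rho$. Deforming it is cheap, but changes by a relative amount $\rho^2$ the distances between points which are aligned with it, and these points fill a much larger region than the lens.

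\section{Preliminaries}
In Sections 2--4, $M$ and $\gamma$ are as in Theorem \ref{main} and $K=(n-1)|H|$. Constants $C$, and those implicit in $\lesssim$, depend only on $N,\delta,H$. We write $|A|$ for the measure of a set, and $[u]_t=u\,1_{\{u>t\}}$.

\subsection{Volume comparison}
For $0<s\le R\le1$,
\begin{equation}\label{BG}
\Big(\frac sR\Big)^N\lesssim\frac{|B_s(x)|}{|B_R(x)|}\lesssim\frac sR,\qquad
\frac{|B_R(x)\setminus B_{R-s}(x)|}{|B_R(x)|}\lesssim\frac sR.
\end{equation}
The second inequality follows from the third, applied at a point at distance $R/2$ from $x$. We also use the Poincar\'e inequality and the maximal inequalities freely.

Let $\gamma_{xz}\colon[0,1]\to M$ be a minimizing geodesic from $x$ to $z$. For fixed $x$, the map $z\mapsto\gamma_{xz}(s)$ pushes the volume on $B_2(x)$ forward to at most $Cs^{-N}\vol$. We call this the contraction estimate.

\subsection{Segment inequalities}
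For $I\subset[0,1]$ put $X_I\varphi(x,z)=\int_I\varphi(\gamma_{xz}(s))\,ds$, and let $X=X_{[0,1]}$. Let $B$ be a ball of radius $R\le1$ and let $\varphi\ge0$. Contracting by the larger of $s$ and $1-s$ gives the segment inequality of \cite{CC}:
\begin{equation}\label{seg}
\fint_{B\times B}X_I\varphi\lesssim|I|\fint_{2B}\varphi.
\end{equation}
The next lemma is an analogue of Drury's Euclidean X-ray estimate \cite{Dr}. Its proof starts with a form of Carlson's inequality.

\begin{lem}\label{xray}
Let $\kappa\in\{0,1\}$. Suppose that $\int_{B_{sR}(y)\cap2B}\varphi^2\le\Lambda s^\kappa|B|$ for all $y\in2B$ and $0<s\le2$. Then for all $a,t>0$,
\[
\fint_{B\times B}[X_I\varphi]_t\lesssim|I|\Big(\frac1a+\frac\Lambda{t^3}\Big(\frac at\Big)^{N-\kappa-3}\Big)\fint_{2B}\varphi^2.
\]
If $\varphi\le a$ on $2B$, the term $1/a$ can be omitted.
\end{lem}

\begin{proof}
First let $\varphi\le a$. On a fixed geodesic put $m_j=\int_I\varphi^j$ and $b=m_1^2/(8m_2)\ge m_1/(8a)$. For each $s$, the set $|s'-s|<b$ contributes at most $\sqrt{2bm_2}=m_1/2$ to $m_1$. By Cauchy--Schwarz on its complement,
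\[
\frac{m_1^2}4\le\frac2b\int_{I\cap\{|s'-s|\ge b\}}\varphi(s')^2|s-s'|^2ds'.
\]
Integrating against $\varphi(s)^2ds$ gives
\[
[m_1]_t^4\le64\iint_{I^2\cap\{|s-s'|\ge t/8a\}}\varphi(s)^2\varphi(s')^2|s-s'|^2ds\,ds'.
\]
Let $\tau=s'-s>0$. Contract $z$ towards $x$ by the factor $s'$, and then $x$ towards the resulting point by the factor $\tau/s'$. This shows that $(x,z)\mapsto(\gamma_{xz}(s),\gamma_{xz}(s'))$ pushes the product measure forward to at most $C\tau^{-N}$ times itself. The two image points are within $2\tau R$ of each other. So
\[
\fint_{B\times B}\varphi^2(\gamma_{xz}(s))\,\varphi^2(\gamma_{xz}(s'))\lesssim\Lambda\tau^{\kappa-N}\fint_{2B}\varphi^2.
\]
Now integrate $\tau^{2+\kappa-N}$ over $\tau\ge t/8a$, using $N>4$, and note that $[m_1]_t\le t^{-3}[m_1]_t^4$.

In general write $\varphi=\varphi_0+[\varphi]_a$. Then $[X_I\varphi]_t\le2[X_I\varphi_0]_{t/2}+2a^{-1}X_I(\varphi^2)$, and \eqref{seg} bounds the last term.
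\end{proof}

\subsection{Heat flow}
Let $P_\tau$ be the heat semigroup and $p_\tau$ its kernel. For $\tau\le1$ and $d=d(x,y)$ we have (see \cite{JLZ,Da})
\begin{equation}\label{heat}
e^{-d^2/3\tau}\lesssim|B_{\sqrt\tau}(x)|\,p_\tau(x,y)\lesssim e^{-d^2/5\tau},\qquad
\sqrt\tau|\nabla p_\tau|+\tau|\partial_\tau p_\tau|\lesssim p_{2\tau}.
\end{equation}
For Lipschitz $\psi$, the Bakry--Ledoux estimate \cite{BL} gives
\begin{equation}\label{BLe}
|\nabla P_\tau\psi|^2+\tfrac{2\tau}n(\Delta P_\tau\psi)^2\le e^{2K\tau}P_\tau|\nabla\psi|^2.
\end{equation}
Following Kuwada \cite{Ku}, we integrate it in space-time. Let $\sigma\colon[0,d]\to M$ be a unit speed geodesic. Let $\eta$ be absolutely continuous, positive on $(0,d)$ and zero at both ends. Differentiating $P_{\eta(s)^2}\psi(\sigma(s))$ and using Cauchy--Schwarz yields
\begin{equation}\label{kuw}
\psi(\sigma(d))-\psi(\sigma(0))\le\int_0^de^{K\eta^2}\sqrt{1+2n\eta'^2}\,\sqrt{P_{\eta^2}|\nabla\psi|^2(\sigma)}\,ds.
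\end{equation}

\subsection{Excess, volumes and flows}
Put $J=[\delta/2,1-\delta/2]$. We quote three results.

\begin{lem}[{\cite[Theorem 2.8, Corollary 3.7]{CN}}]\label{CNlem}
{\rm(a)} Let $d=d(x,y)\le1$ and $e=d(x,\cdot)+d(y,\cdot)-d$. If $z$ is in the middle third of $\gamma_{xy}$ and $\rho\le1/C$, then $\fint_{B_{\rho d}(z)}e\lesssim\rho^2d$.

{\rm(b)} If $t,t'\in J$ and $s\le1/C$, then $|B_s(\gamma(t))|\lesssim|B_s(\gamma(t'))|$.
\end{lem}

\begin{lem}[{\cite[Lemma 3.7]{KW}, \cite[Lemma 4.2]{KL}}]\label{KWlem}
Let $\phi_u$ be the flow of a smooth vector field $Y$, and let $\eps,R\le1$. Suppose $|\divr Y|\le C$ on $B_{10R}(\phi_ux)$ for $0\le u\le\eps$, and put $\mu=\int_0^\eps\sup_{s\le R}\fint_{B_s(\phi_ux)}|\nabla Y|\,du$. Then for $s\le R/10$, all but a fraction $C'\mu$ of the points $z\in B_s(x)$ satisfy $\phi_uz\in B_{2s}(\phi_ux)$ for $0\le u\le\eps$.
\end{lem}

\section{Estimates for the gradient flow}
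Assume $t_1<t_2$, and set
\[
o_i=\gamma(t_i),\qquad\eps=t_2-t_1=\rho^{N+3},\qquad\lambda=\rho^2.
\]
We may assume that $\eps$ is small, since otherwise the sets $\mathcal C_i$ can be empty. If $r\ge\eps/\lambda$, the identity on $B_r(o_1)\cap B_r(o_2)$ proves the theorem, by \eqref{BG}. So from now on
\[
r\le\eps/\lambda\le\lambda^2.
\]

The following lemma refines the estimates of \cite[Section 2]{CN}. The large constant $L$ is fixed in Lemma \ref{conf}.

\begin{lem}\label{hlem}
There are a smooth function $h$ and a number $c_h\in[1,1+Cr^2]$ such that $\omega:=c_h-|\nabla h|^2\ge0$ and, with $f=|\Hess h|$ and $q=1+1/N$:
\begin{enumerate}
\item[(i)] $|P_\tau h(\gamma(t))-t|\lesssim r^2$ for $t\in J$ and $\tau\le L^2r^2$;
\item[(ii)] $\int_J\fint_{B_s(\gamma(t))}f^2\,dt\lesssim r^2/s^2$ for $s\le Lr$;
\item[(iii)] for $t\in J$ we have $|\Delta h|\lesssim1$ on $B_{Lr}(\gamma(t))$, and
$\fint_{B_{Lr}(\gamma(t))}(rf^2+\omega/r+|\nabla\omega|^q)\lesssim1$.
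\end{enumerate}
\end{lem}

\begin{proof}
Let $t\in J'=[\delta/3,1-\delta/3]$ and $B^t=B_{2Lr}(\gamma(t))$. Let $\chi$ be smooth, convex, constant near $0$, with $\chi(s)=s$ for $s\ge\delta/4$. Put
\[
h_\tau=P_\tau\chi(d(\gamma(0),\cdot)),\quad\bar h_\tau=P_\tau\chi(d(\gamma(1),\cdot)),\quad e_\tau=h_\tau+\bar h_\tau-1\ge0.
\]
Laplacian comparison gives $\Delta h_\tau,\Delta\bar h_\tau\le C$. Hence $|h_\tau(\gamma(t))-t|+e_\tau(\gamma(t))\lesssim\tau$.

Let $\omega_\tau=e^{2K\tau}-|\nabla h_\tau|^2\ge0$. Along $\gamma$ we have $\omega_\tau\le e^{2K\tau}+1-2(h_\tau\circ\gamma)'$, so
\begin{equation}\label{omint}
\int_{J'}\omega_\tau(\gamma(t))\,dt\lesssim\tau\qquad(\tau\le1).
\end{equation}
By Bochner's formula, $Q_\tau:=(\partial_\tau-\Delta)\omega_\tau\ge2|\Hess h_\tau|^2$. Since $\omega_\tau$ is bounded and $M$ is stochastically complete,
\begin{equation}\label{duh}
\omega_\tau=P_{\tau-\tau_0}\omega_{\tau_0}+\int_{\tau_0}^\tau P_{\tau-\sigma}Q_\sigma\,d\sigma,\qquad\tau>\tau_0:=r^2/2.
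\end{equation}

We take $h=h_\tau$ for a suitable $\tau\in[r^2,2r^2]$. Any choice satisfies (i). For $v\le2r^2$, \eqref{heat} gives
\begin{equation}\label{ker}
\fint_{B^t}p_{2v}(\cdot,y)+\Big(\frac{\sqrt v}r\Big)^N\sup_{B^t}p_{2v}(\cdot,y)\lesssim p_{10r^2}(\gamma(t),y).
\end{equation}
Thus $|\Delta e_\tau|\lesssim r^{-2}e_{10r^2}(\gamma(t))\lesssim1$ on $B^t$, which bounds $\Delta h_\tau$ from below.

Next, $s^2\fint_{B_s(\gamma(t))}Q_\tau\lesssim\int_0^{8L^2r^2}P_\sigma Q_\tau(\gamma(t))\,d\sigma$ for all $s\le2Lr$. By \eqref{duh} and \eqref{omint}, the integral of the right side over $\tau\in[r^2,2r^2]$ and $t\in J'$ is $\lesssim r^4$. Also $\fint_{B^t}\omega_\tau\lesssim\omega_{\tau+r^2}(\gamma(t))$.

Finally, interpolating in \eqref{ker} gives
\[
\Big(\fint_{B^t}|\nabla p_v(\cdot,y)|^q\Big)^{1/q}\lesssim v^{-1/2}(r/\sqrt v)^{N/(N+1)}p_{10r^2}(\gamma(t),y),
\]
which is integrable at $v=0$. Differentiate \eqref{duh} and use $p_{10r^2}\lesssim p_{30r^2-\sigma}$ for $\sigma\le2r^2$. This gives
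\[
\fint_{r^2}^{2r^2}\Big(\fint_{B^t}|\nabla\omega_\tau|^q\Big)^{1/q}d\tau\lesssim r^{-1}\omega_{30r^2}(\gamma(t)).
\]
By Markov's inequality some $\tau$ satisfies (ii) together with
\[
\int_{J'}\Big[\fint_{B^t}(rf^2+\omega/r)+\Big(\fint_{B^t}|\nabla\omega|^q\Big)^{1/q}\Big]dt\lesssim r.
\]
Since $B_{Lr}(\gamma(t))\subset B^{t'}$ for $|t-t'|\le r$, (iii) follows.
\end{proof}

Let $\phi_u$ be the flow of $\nabla h$ and let $F=\phi_\eps$. On trajectories which stay in the balls of (iii), the Jacobian of $\phi_u$ lies between $e^{-C|u|}$ and $e^{C|u|}$. We use this without comment.

\begin{lem}\label{conf}
There is $A\ge2$, independent of $L$, such that the following holds with $L=10^7A$. For $s\le10^4r$, all but a fraction $C\eps r^2/s^2$ of the points $y\in B_s(o_1)$ satisfy $\phi_uy\in B_{As}(\gamma(t_1+u))$ for $0\le u\le\eps$.
\end{lem}

\begin{proof}
Let $\mu_t=p_{s^2}(\gamma(t),\cdot)\vol$. By \eqref{BLe} and the Riesz theorem there is a vector field $v_t$ with $\|v_t\|_{L^2(\mu_t)}\le e^{Ks^2}$ such that $\partial_t\int\psi\,d\mu_t=\int\langle\nabla\psi,v_t\rangle d\mu_t$ for Lipschitz $\psi$. Hence
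\[
\|v_t-\nabla h\|^2_{L^2(\mu_t)}\le\varpi(t)^2:=e^{2Ks^2}+c_h-2\partial_tP_{s^2}h(\gamma(t)),
\]
and $\int_J\varpi^2\lesssim r^2$ by (i).

Choose $A_0$ by \eqref{heat} so that $\int d(\gamma(t),\cdot)\,d\mu_t\le A_0s$, and let $A=2A_0+2$. Put $y_t=\phi_{t-t_1}y$ and $\Phi(t)=\int\min(d(y_t,\cdot),As)\,d\mu_t$. If $y_t$ leaves $B_{As}(\gamma(t))$, then $\Phi$ has increased by at least $s$ at the first exit time. Until then, the first variation formula gives
\[
|\Phi'(t)|\le\varpi(t)+Cs\fint_{B_{2As}(\gamma(t))}Xf(y_t,z)\,dz.
\]
By \eqref{seg}, Lemma \ref{CNlem}(b) and (ii), the average over $y$ of $\int|\Phi'|^2$, taken up to the earlier of $t_2$ and the exit time, is $\lesssim r^2$. An exit forces this integral to be at least $s^2/\eps$.
\end{proof}

Let $\Mx$ be the centered maximal operator with radii at most $10^5r$, and let $U=B_{10^3r}(o_1)$. Call $z\in U$ \emph{confined} if $\phi_uz\in B_{10^4Ar}(\gamma(t_1+u))$ for $0\le u\le\eps$. For such $z$ define $g(z)\ge0$ and $W(z)$ by
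\[
g(z)^2=\min\Big\{1,\ \eps\int_0^\eps(\Mx f)^2(\phi_uz)\,du\Big\},\qquad W(z)=\int_0^\eps\Mx|\nabla\omega|(\phi_uz)\,du.
\]
Set $g=1$, $W=0$ on the rest of $U$, and $g=W=0$ outside $U$. For a small constant $c_0$ let
\[
G=\{z\in U:g(z)\le c_0\},\qquad V=\sup_{|w|\le\Theta}(g^2+W)\circ\phi_w,\qquad\Theta=6\min(r,\eps).
\]

\begin{lem}\label{lusin}
\begin{enumerate}
\item[(a)] $\int V\lesssim\eps|B_r(o_1)|$, and $\fint_{B_s(o_1)}g^2\lesssim\eps r^2/s^2$ for $s\le10^3r$.
\item[(b)] For $x,z\in G$ and $s\le10^3r$ we have $d(Fx,Fz)\le8d(x,z)$, $|B_s(Fx)|\lesssim|B_s(x)|$, and
\[
\big|h(Fz)-h(Fx)-h(z)+h(x)\big|\lesssim d(x,z)(W(x)+W(z)).
\]
\item[(c)] For any $y$, the function $d(y,F\,\cdot)$ on $G$ has an $8$-Lipschitz extension $\psi$ to $M$. If $\sigma$ lies in $B_{500r}(o_1)$ and $\eta\lesssim\rho r$ are as in \eqref{kuw}, then
\[
\psi(\sigma(d))-\psi(\sigma(0))\le d+C\int_0^d\big(\lambda+\eta'^2+P_{\eta^2}g(\sigma)\big)ds.
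\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Apply Lemma \ref{conf} with $s=2000r$. The exceptional points contribute $\lesssim\eps|B_r(o_1)|$ to $\int\sup_wg^2\circ\phi_w$. All other contributions to $V(z)$ come from trajectories staying within $2\cdot10^4Ar$ of $\gamma(t_1+u)$, and are bounded by
\[
\int_{-\Theta}^{\eps+\Theta}\big(\eps(\Mx f)^2+\Mx|\nabla\omega|\big)(\phi_uz)\,du.
\]
The first claim follows from the maximal inequalities and Lemma \ref{hlem}(ii),(iii). The second follows in the same way from Lemma \ref{conf} at scale $s$, because on $B_{As}(\gamma(t))$
\[
(\Mx f)^2\lesssim\big(\Mx(f1_{B_{2As}(\gamma(t))})\big)^2+\sum_{s\le2^js\le Lr}\fint_{B_{2^js}(\gamma(t))}f^2.
\]

(b) Lemma \ref{KWlem} applies at $x$ and $z$ with $\mu\le c_0$. Use it with radius $2d(x,z)$. For small $c_0$ the two good sets meet, so $d(\phi_ux,\phi_uz)\le8d(x,z)$ for $0\le u\le\eps$. The same lemma for the reversed flow gives the volume bound. The last claim follows from $h(Fz)-h(z)=c_h\eps-\int_0^\eps\omega(\phi_uz)\,du$ and the pointwise Poincar\'e inequality $|\omega(a)-\omega(b)|\lesssim d(a,b)(\Mx|\nabla\omega|(a)+\Mx|\nabla\omega|(b))$.

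(c) Take any $8$-Lipschitz extension. On $G$ we have $\|dF\|\le\exp\int_0^\eps f\circ\phi_u\le e^g$. So $|\nabla\psi|^2\le1+Cg+64\cdot1_{M\setminus U}$ almost everywhere. Insert this in \eqref{kuw}, and use $g\le1$ and $P_{\eta^2}1_{M\setminus U}(\sigma)\lesssim\eta^2/r^2$.
\end{proof}

\begin{lem}\label{center}
$F$ maps all but a fraction $C\lambda$ of $B_r(o_1)$ into $B_r(o_2)$.
\end{lem}

\begin{proof}
Let $\psi$ correspond to $y=o_2$. Lemmas \ref{conf} and \ref{lusin}(a) with $s=\lambda r$ give a point of $G\cap B_{\lambda r}(o_1)$ which is mapped into $B_{A\lambda r}(o_2)$. So $\psi(o_1)\le C\lambda r$.

For $z\in B_r(o_1)$ apply Lemma \ref{lusin}(c) to a minimizing geodesic from $o_1$ to $z$, with $\eta(s)=\rho r^{1/4}\min(s,d-s)^{3/4}$. Then $\int\eta'^2\lesssim\lambda r$. It remains to bound $\int P_{\eta^2}g$, to which $s\le\lambda r$ contributes at most $\lambda r$.

For $a\ge\lambda r$ let $I=[a,2a]\cap[0,d/2]$, if this is nonempty. Here $\eta(a)\le a$. By \eqref{heat}, \eqref{BG} and Lemma \ref{lusin}(a),
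\[
\int_IP_{\eta^2}(g^2)(\sigma)\lesssim\frac{\eta(a)\,(a/\eta(a))^N}{|B_a(o_1)|}\int g^2e^{-d(o_1,\cdot)/a}\lesssim\Big(\frac a{\eta(a)}\Big)^{N-1}\frac{\eps r^2}a.
\]
By Cauchy--Schwarz, $\int_IP_{\eta^2}g\lesssim\lambda r(a/r)^{(N-1)/8}$. The sum over dyadic $a$ is $\lesssim\lambda r$.

The second half of the geodesic contributes at most $Cr\int_{1/2}^1\Mx g(\gamma_{o_1z}(s))\,ds$. By the contraction estimate this integral has mean square $\lesssim\eps$. So it is at most $\lambda$ outside a fraction $C\eps/\lambda^2\le C\lambda$ of the points $z$. The remaining $z\in G$ satisfy $d(o_2,Fz)\le d(o_1,z)+C\lambda r$. The annulus estimate in \eqref{BG} finishes the proof.
\end{proof}

\section{Sharp bilipschitz control}
Let $\ell$ range over the scales $2r,r,r/2,\dots$, and put $\theta=3\min(\ell,\eps)\le\Theta$. We introduce four functions of a pair $(x,z)$, all set to zero if $d(x,z)>20\ell$. The first two are
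\[
R_\ell=[\ell Xf]_{\lambda\ell/\theta},\qquad E_\ell=\theta\,X\big(\ell f^2+[\,|\nabla\omega|\,]_{\lambda/\eps}\big).
\]
If $\ell>\eps$, let $R_\ell'(x,z)=\fint_0^\eps R_\ell(\phi_ux,\phi_uz)\,du$, and define $E'_\ell$ from $E_\ell$ in the same way. If $\ell\le\eps$, let $E'_\ell=0$ and
\[
R'_\ell=\int_0^\ell[X_{I_v}g_v]_{t_v}\frac{dv}v,\qquad g_v=|v\,\partial_vP_{v^2}g|.
\]
Here, with $\nu=v/(\rho\ell)$ and $\beta=\min\{\frac{N-4}4,\frac1{2N}\}$,
\[
I_v=\{s\in[0,1]:\min(s,1-s)\le\nu\},\qquad t_v=\lambda\min(\nu,1/\nu)^\beta.
\]
A small constant $c\in(0,1)$ will be chosen at the end. Only constants written $C(c)$ depend on it.

\begin{lem}\label{good}
There is $\mathcal G\subset B_r(o_1)$ of relative volume at least $1-C(c)\lambda$ such that every $x\in\mathcal G$ satisfies
\[
Fx\in B_r(o_2),\qquad\omega(x)\le\lambda,\qquad V(x)\le\Mx V(x)\le c\rho^{N+1},
\]
and for every $\ell$ the functions
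\begin{align*}
R(z)&=R_\ell(x,z)+R'_\ell(x,z)+1_G(z)R_\ell(Fx,Fz),\\
E(z)&=E_\ell(x,z)+E'_\ell(x,z)+1_G(z)E_\ell(Fx,Fz)
\end{align*}
satisfy $\int(\rho R+E)\le c\rho^{N+1}|B_\ell(x)|$.
\end{lem}

\begin{proof}
Let $\Omega_i\subset B_r(o_i)$ be the set where $\Mx(f^2)\le1/(\lambda r)$. For $i=1$ impose the three pointwise conditions of the lemma as well. By Lemmas \ref{hlem}(iii), \ref{lusin}(a) and \ref{center}, this removes a fraction at most $C(c)\lambda$. Put
\[
\Psi_\ell(x)=|B_\ell(x)|^{-1}\int(\rho R_\ell+E_\ell)(x,z)\,dz,
\]
and define $\Psi'_\ell$ similarly from $R'_\ell,E'_\ell$. By Lemma \ref{lusin}(b), the terms involving $Fx$ contribute at most $C\Psi_\ell(Fx)|B_\ell(x)|$. Since $\eps=\lambda\rho^{N+1}$, Markov's inequality reduces the lemma to
\begin{equation}\label{sum}
\sum_\ell\Big(\int_{\Omega_1}(\Psi_\ell+\Psi'_\ell)+\int_{\Omega_2}\Psi_\ell\Big)\lesssim\eps|B_r(o_1)|.
\end{equation}
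For each $\ell$, consider the balls $B=B_{30\ell}(x_0)$ with $x_0$ in a maximal $\ell$-separated subset of $\Omega_i$. The balls $2B$ have bounded overlap. We estimate averages over $B\times B$. For $\ell>\eps$, a change of variables shows that these estimates for $R_\ell,E_\ell$ also control $\Psi'_\ell$.

\emph{Step 1: $E_\ell$.} By \eqref{seg} and Lemma \ref{hlem}(iii), its contribution to \eqref{sum}, divided by $|B_r(o_1)|$, is at most a constant times
\[
\sum_\ell\theta\big(\ell/r+(\eps/\lambda)^{1/N}\big)\lesssim\eps+\eps\log(1/\lambda)(\eps/\lambda)^{1/N}\lesssim\eps.
\]

\emph{Step 2: $R_\ell$.} Let $m=\fint_{2B}f^2$. Then
\[
m\lesssim r^{-1}\min\{\lambda^{-1},(r/\ell)^N\}\le(\rho r)^{-1}(r/\ell)^{N/2}.
\]
Apply Lemma \ref{xray} to $\ell f$ with $\kappa=0$, $\Lambda=C\ell^2m$, $t=\lambda\ell/\theta$ and $a=(t^N/\Lambda)^{1/(N-2)}$. Using $\theta^2\le9\eps\ell$, we get
\[
\fint_{B\times B}R_\ell\lesssim\theta\ell m\,(\theta^2m\lambda^{-N})^{\frac1{N-2}}\lesssim\rho^{-1}\eps\sqrt{\ell r}\,m.
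\]
So scale $\ell$ contributes $\lesssim\eps\sqrt{\ell/r}\,|B_r(o_1)|$ to \eqref{sum}, and this is summable.

\emph{Step 3: a Morrey bound for $g$.} Let $\ell\le\eps$, $x_0\in\Omega_1$ and $\Lambda=\rho^{N+1}$. We claim that
\begin{equation}\label{morrey}
\int_{B_s(y)}g^2\lesssim\Lambda\frac s\ell|B|\qquad(y\in2B,\ s\le\ell).
\end{equation}
The function $h$ is nondecreasing along the flow, and grows at rate at least $1/2$ where $\omega\le1/2$. So a trajectory spends total time $\lesssim s$ in $B_s(y)\cap\{\omega\le1/2\}$. Averaging $g^2\le V\circ\phi_w$ over $0\le w\le\ell$ bounds the integral of $g^2$ over this set by $C(s/\ell)\int_{3B}V$, which suffices.

On $\{\omega>1/2\}$ we have $g\le4\tilde\omega$, where $\tilde\omega=\omega-\omega(x_0)$. Note that $|\nabla\tilde\omega|\le4f$ and $\ell^2\Mx(f^2)(x_0)\le2\Lambda$. Telescoping the Poincar\'e inequality at $x_0$ gives $\fint_{3B}\tilde\omega^2\lesssim\Lambda$. Telescoping from $B_\ell(y)$ to $B_s(y)$ over dyadic radii $s'$, and using the second inequality of \eqref{BG}, gives
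\[
\|\tilde\omega\|_{L^2(B_s(y))}\lesssim\sqrt{\Lambda|B|}\Big(\sqrt{\frac s\ell}+\sum_{s\le s'\le\ell}\sqrt{\frac s{s'}}\,\frac{s'}\ell\Big)\lesssim\sqrt{\Lambda|B|\,s/\ell}.
\]
This proves \eqref{morrey}.

For $s\ge\ell$ the left side of \eqref{morrey} is $\lesssim\Lambda(s/\ell)^N|B|$, by the bound on $\Mx V(x_0)$. Hence $\int g^2e^{-d(y,\cdot)/s}\lesssim\Lambda(s/\ell)|B|$ for $s\le60\ell$. By \eqref{heat}, $g_v^2\lesssim P_{2v^2}(g^2)$. So for $v\le\ell$, $y\in2B$ and $s\le60\ell$,
\[
g_v(y)^2\lesssim\Lambda\frac v\ell\frac{|B|}{|B_v(y)|}\lesssim\rho^2\nu^{1-N},\qquad
\int_{B_s(y)\cap2B}g_v^2\lesssim\Lambda\frac s\ell|B|.
\]
For $s\le v$ the last bound follows from the first and \eqref{BG}. For $s\ge v$ it follows from $P_{2v^2}1_{B_s(y)}\lesssim e^{-d(y,\cdot)/s}$.

\emph{Step 4: $R'_\ell$ for $\ell\le\eps$.} Apply Lemma \ref{xray} to $g_v$ with $\kappa=1$. If $\nu\ge1$, take $a=C\rho\nu^{(1-N)/2}$ and omit the term $1/a$. If $\nu<1$, take $a=\rho$ and use $|I_v|\le2\nu$. Since $\Lambda\rho^{N-4}\lambda^{1-N}=\rho^{-1}$, the choice of $\beta$ gives in both cases
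\[
\fint_{B\times B}[X_{I_v}g_v]_{t_v}\lesssim\rho^{-1}\min(\nu,1/\nu)^\beta\fint_{2B}g_v^2.
\]
For fixed $v$, the sum of $\min(\nu,1/\nu)^\beta$ over $\ell$ is bounded. So the contribution to \eqref{sum} is $\lesssim\int_0^\infty\|g_v\|_{L^2}^2\,dv/v$. By the spectral theorem this is $\lesssim\|g\|_{L^2}^2\lesssim\eps|B_r(o_1)|$.
\end{proof}

Fix $x\in\mathcal G$ and $\ell$. For $z\in B_\ell(x)$ put
\begin{gather*}
a=h(z)-h(x),\qquad b=\sqrt{d(x,z)^2-a^2+\lambda\ell^2}\ge\rho\ell/2,\\
S=\frac1\ell\int_{-\theta}^\theta R(\phi_wz)\,dw,\qquad\mathcal E=\ell bS+\ell^2S^2+\lambda\ell^2.
\end{gather*}
The number $b$ plays the role of the distance transverse to the flow.

\begin{lem}\label{pair}
For all $z\in B_\ell(x)$ outside a set of volume $Cc\rho^{N-1}|B_\ell(x)|$,
\begin{gather}
\big|d(x,\phi_wz)^2-b^2-(a+w)^2\big|\le C\mathcal E\qquad(|w|\le\theta),\label{pyth}\\
d(Fx,Fz)^2\le d(x,z)^2+C\mathcal E.\label{dist}
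\end{gather}
\end{lem}

\begin{proof}
Discard the points $z$ with $V(z)>\lambda$ or $\fint_{-\theta}^\theta E(\phi_wz)\,dw>\lambda$. By Lemma \ref{good} they have the stated volume. For the others, $\phi_wz\in G$ when $|w|\le\theta$. By Fubini we may assume that the pairs on the paths below avoid the cut locus at almost every time.

\emph{Step 1: a path estimate.} Let $D(x',z')=d(x',z')^2-(h(z')-h(x'))^2$. Consider a path of pairs $(x',z')$ with $d=d(x',z')\le20\ell$, in which each point is either fixed or follows the flow. Let $T$ be the unit tangent of $\gamma_{x'z'}$, let $k=\langle\nabla h,T\rangle$, and let $\bar k$ be the mean of $k$. The motion of $z'$ contributes
\[
2d\,(k(z')-\bar k)+2d\,\bar k\,(1-|\nabla h|^2(z'))
\]
to $D'$, and the motion of $x'$ contributes a symmetric term.

Replacing $T$ by $-T$ if necessary, assume $\bar k\ge0$, and put $\xi=\nabla h-T$. The mean of $|\xi|^2$ is at most $2(1-\bar k^2)+Cr^2$. So $d\max|\xi|\lesssim\sqrt{D+\lambda\ell^2}+d^2Xf$. Moreover
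\[
|\Hess h(T,T)|\le f|\xi|+\tfrac12|\nabla\omega|,\qquad\omega(z')\le\omega(x')+d\,X|\nabla\omega|.
\]
It follows that
\[
|D'|\lesssim\ell\Big(\sqrt{D+\lambda\ell^2}\,Xf+\ell^2X(f^2)+\ell X|\nabla\omega|+\omega(x')+r^2\Big).
\]
Suppose that the path has duration at most $2\theta$, and that
\begin{equation}\label{adm}
\omega(x')\le3\lambda,\qquad\int R_\ell\lesssim\ell S,\qquad\int E_\ell\lesssim\lambda\theta.
\end{equation}
Then $\int Xf\lesssim S+\lambda$ and $\int(\ell X(f^2)+X|\nabla\omega|)\lesssim\lambda$. Therefore
\[
\operatorname{osc}D\lesssim\ell S\max\sqrt{D+\lambda\ell^2}+\lambda\ell^2.
\]
If $D\lesssim(b+\ell S)^2$ at one point of the path, the same then holds on the whole path, and $\operatorname{osc}D\lesssim\mathcal E$.

We have $\omega(\phi_ux)\le\omega(x)+2W(x)\le3\lambda$ for $0\le u\le\eps$. So \eqref{adm} holds for the paths $(x,\phi_wz)$ and $(Fx,\phi_wFz)$, $|w|\le\theta$. Along the first, $\int\omega(\phi_wz)\,dw\lesssim\lambda\ell$, so $h(\phi_wz)-h(x)=a+w+O(\lambda\ell)$. This proves \eqref{pyth}.

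\emph{Step 2: passing between the two paths.} We find $z'=\phi_wz$ with $|w|\le\theta$ and
\begin{equation}\label{mid}
D(Fx,Fz')\le D(x,z')+C\mathcal E.
\end{equation}
If $\ell>\eps$, choose $w$ at which $R'_\ell(x,\phi_wz)$ and $E'_\ell(x,\phi_wz)$ are at most three times their averages. Then the path $(\phi_ux,\phi_uz')$, $0\le u\le\eps$, satisfies \eqref{adm}, and \eqref{mid} follows.

If $\ell\le\eps$, the interval $|a+w|\le b$ lies in $[-\theta,\theta]$. Choose $w$ in it with $R'_\ell(x,z')\le\ell S/b$. By \eqref{pyth}, $d:=d(x,z')\lesssim b+\ell S$. We claim that
\begin{equation}\label{mid2}
d(Fx,Fz')^2\le d^2+C\lambda\ell^2+Cd^2\min\{1,R'_\ell(x,z')\}.
\end{equation}
For $d\le\rho\ell$ this follows from Lemma \ref{lusin}(b). Otherwise use Lemma \ref{lusin}(c) with $y=Fx$ and $\eta(s)=\rho\ell\min(s,d-s)/d$. Here $\int\eta'^2=\lambda\ell^2/d\le d$. On the geodesic,
\[
P_{\eta^2}g\le P_{\ell^2}g+\int_\eta^\ell g_v\frac{dv}v,\qquad P_{\ell^2}g\lesssim\sqrt{\Mx V(x)}\le\lambda.
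\]
Since $\int t_v\,dv/v\lesssim\lambda$, the mean of $P_{\eta^2}g$ along the geodesic is at most $C\lambda+R'_\ell(x,z')$. It is also at most $1$. This proves \eqref{mid2}. The error in \eqref{mid2} is $\lesssim\mathcal E$, and by Lemma \ref{lusin}(b) applying $F$ changes $h(z')-h(x)$ by $O(\lambda\ell)$. So \eqref{mid} holds.

Following the first path, then \eqref{mid}, then the second path, we get $D(Fx,Fz)\le D(x,z)+C\mathcal E$. Lemma \ref{lusin}(b) turns this into \eqref{dist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x,y\in\mathcal G$ be distinct, and choose $\ell$ with $\ell/2<d:=d(x,y)\le\ell$. We show that $d(Fx,Fy)\le(1+C\lambda)d$. Rescale lengths and flow time so that $\ell=1$.

Let $Z$ be the open set of points within $\rho d$ of the middle third of $\gamma_{xy}$ at which the excess $e$ is less than $C_1\lambda$. Apply Lemma \ref{CNlem}(a) to $\gtrsim1/\rho$ disjoint balls of radius $\rho d$. For a suitable $C_1$ this gives $|Z|\gtrsim\rho^{N-1}|B_1(x)|$. If $c$ is small, the set $Z_0\subset Z$ where Lemma \ref{pair} holds for both $x$ and $y$ satisfies
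\begin{equation}\label{Z}
|Z_0|\gtrsim\rho^{N-1}|B_1(x)|.
\end{equation}
Indicate the base point by a subscript, and put $b=b_x+b_y$, $S=S_x+S_y$. If $bS\le\lambda$ at some $z\in Z_0$, then $\mathcal E_x+\mathcal E_y\lesssim\lambda$ there. By \eqref{dist},
\[
d(Fx,Fy)\le d(x,z)+d(y,z)+C\lambda\le d+C\lambda,
\]
as required. Suppose instead that $bS>\lambda$ on all of $Z_0$.

Let $T(z)$ be the measure of $\{w:|w|\le\theta/100,\ \phi_wz\in Z\}$. We claim that $T\lesssim S/\rho$ on $Z_0$. This is trivial if $S\ge\rho$. Otherwise $b>\rho>S$, so $\mathcal E_x+\mathcal E_y\lesssim bS$. For $|w|\le\theta/100$ the point $\phi_wz$ is at least $1/20$ away from $x$ and $y$. By \eqref{pyth}, $e(\phi_wz)$ differs by $O(bS)$ from
\[
\sqrt{b_x^2+(a_x+w)^2}+\sqrt{b_y^2+(a_y+w)^2}-d.
\]
This function has second derivative $\gtrsim b^2$. It is at least $-CbS$ on the whole interval, and at most $CbS$ when $\phi_wz\in Z$. Considering the midpoint of two such values of $w$ gives $T^2\lesssim S/b\le S^2/\lambda$, which is the claim.

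A change of variables now gives
\[
|Z_0|\lesssim\frac1\rho\int_{Z_0}\frac ST\lesssim\frac1\rho\int(R_x+R_y)(z')\int_{-\theta}^\theta\frac{1_Z}{T}(\phi_{-w}z')\,dw\,dz'.
\]
Each interval of length $\theta/100$ contributes at most $1$ to the inner integral. So Lemma \ref{good} gives $|Z_0|\lesssim c\rho^{N-1}|B_1(x)|$. For small $c$ this contradicts \eqref{Z}.

Thus $F$ is $(1+C\lambda)$-Lipschitz on $\mathcal G$. The function $1-h$ satisfies Lemma \ref{hlem} for the reversed geodesic. So there is a corresponding set $\mathcal G'\subset B_r(o_2)$ for $F^{-1}$. Take $\mathcal C_1=\mathcal G\cap F^{-1}(\mathcal G')$ and $\mathcal C_2=F(\mathcal C_1)$. The volume bounds follow from $F(\mathcal G)\subset B_r(o_2)$, $F^{-1}(\mathcal G')\subset B_r(o_1)$, the Jacobian bound and Lemma \ref{CNlem}(b).
\end{proof}

\section{Optimality of the exponent}
We prove Theorem \ref{sharp}. Let $m=n-1\ge3$. For small $\rho$ put $\ell=\rho^{2/m}$ and $s_0=\rho\ell$. Constants are now independent of $\rho$, and $o(1)$ refers to $\rho\to0$. As in \cite{CN2}, we use a family of Ricci positive cross sections with a common volume form.

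\subsection{The cross sections}
On $\R^m$ consider the vectors of differential operators
\[
\mathsf P=(\partial_2,-\partial_1,0,\dots,0),\qquad\mathsf Q=(\partial_1\partial_3,\ \partial_2\partial_3,\ -\partial_1^2-\partial_2^2,\ 0,\dots,0).
\]
For $\chi\in C_c^\infty$ with $\int\chi\ne0$, the tensor $k_{ij}=(\mathsf P_i\mathsf Q_j+\mathsf P_j\mathsf Q_i)\chi$ is trace free and divergence free. Let $\psi(\xi)=-\frac12\log(1+|\xi|^2)$. To a line with unit direction $T$ associate the quadratic form
\[
\mathcal K_\beta(e,e)=-\int_{\rm line}\partial_e^2\big(\psi+\beta k(T,T)\big),\qquad e\perp T.
\]
Direct computation gives $\mathcal K_0\le\pi$, with $\mathcal K_0=\pi\,\mathrm{Id}$ for lines through $0$.

For $T_0=(e_1+e_3)/\sqrt2$ we have $k(T_0,T_0)=\partial_2(\partial_1\partial_3-\partial_1^2-\partial_2^2)\chi$. Its integrals over lines parallel to $T_0$ form a compactly supported function on $T_0^\perp$. This function is not zero, as its Fourier transform shows. So after translating $\chi$ and possibly changing its sign, there is a unit $e\perp T_0$ with
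\begin{equation}\label{lens}
\mathcal K_\beta(e,e)>\pi\quad\text{on the line }\R T_0,\text{ for all }\beta>0.
\end{equation}

On $S^m=\R^m\cup\{\infty\}$ define the smooth metrics
\[
g_\beta=(1+|x|^2)^{\rho-2}(s_0^2+|x|^2)^{-\rho}\exp\big(2\beta\rho\,k(x/s_0)\big)_{ij}\,dx^idx^j.
\]
They have a common volume form. Up to a constant factor, $g_0$ is the geometric mean, with weights $1-\rho/2$ and $\rho/2$, of the round metrics $g^A=(1+|x|^2)^{-2}dx^2$ and $g^B=s_0^2(s_0^2+|x|^2)^{-2}dx^2$. Also $g_\beta=(1+o(1))g^A$. The tensor
\[
\Ric(e^{2w}dx^2)=-(m-2)\big(\nabla^2w+|dw|^2dx^2-dw\otimes dw\big)-\Delta w\,dx^2
\]
is concave in $w$, so $\Ric(g_0)\ge g^A+\rho g^B$. Call $s_0\operatorname{supp}k$ the \emph{core}. There $|\Ric(g_\beta)-\Ric(g_0)|\le C\beta\rho/s_0^2$. Hence we can fix $\beta_0>0$ such that for $0\le\beta\le\beta_0$,
\[
\Ric(g_\beta)>0,\qquad\Ric(g_\beta)\gtrsim\rho s_0^{-2}\ \text{on the core},\qquad\mathcal K_\beta\le7/2\ \text{on all lines}.
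\]

\begin{lem}\label{four}
There is $c>0$ such that the following holds for small $\rho$. Every subset of $[0,1]\times(S^m,g_{\beta_0})$ whose complement has volume at most $c\rho^2$ contains four points, at mutual distances at least $cs_0$, which admit no $(1+c\rho^2)$-bilipschitz embedding into $\R\times(S^m,g_0)$.
\end{lem}

\begin{proof}
Measure lengths in units of $\ell$, and let $d_0$ be the distance from the origin. The connection of $g_\beta$ differs from that of $g^A$ by $O(\rho/(\rho+d_0))$, and its curvature is $O(\ell^2+\rho/(\rho^2+d_0^2))$. So a geodesic of length at most $2$ turns by $O(\rho\log(1/\rho))$ relative to $g^A$. In particular it is not closed, and its curvature operator $\mathcal R$ is bounded in $L^1$.

Consider geodesics of length $L\le1$ as $\rho\to0$, passing to subsequences freely. In the coordinates $\xi=x/s_0$ they either escape to infinity or converge to a part of a line. For bounded $\xi$, with $\hat k=\psi\,\mathrm{Id}+\beta k$,
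\[
\rho\,\langle\mathcal Rv,v\rangle=-\partial_v^2\hat k_{TT}-\partial_T^2\hat k_{vv}+2\partial_v\partial_T\hat k_{vT}+o(1).
\]
The last two derivatives integrate to zero over a full line. By the curvature bound, the region $|\xi|>R$ contributes $O(1/R)+o(1)$ to $\int|\mathcal R|$. So $\mathcal R\,ds$ converges to a point mass at some $s_*\in[0,L]$. If $s_*$ is interior, the mass $\mathcal K$ is either $0$ or the form $\mathcal K_\beta$ of the limit line. The normal Jacobi matrix solves $Y(s)=s-\int_0^s(s-t)\mathcal RY\,dt$, and hence
\[
L^{-1}Y(L)=\mathrm{Id}-\frac{s_*(L-s_*)}L\,\mathcal K+o(1).
\]
Since $\mathcal K_\beta\le7/2$, there are no conjugate points. By Klingenberg's lemma the injectivity radius is at least $1$.

In a parallel frame, $-\nabla_x\nabla_y\frac12d^2$ equals $LY(L)^{-1}$ on normal vectors and the identity on tangent vectors. For $g_0$ its norm is at most $A(L)+o(1)$, where $A(L)=(1-\pi L/4)^{-1}$. The same bound holds on $\R\times(S^m,g_0)$. Put
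\[
\mathcal Q=d(x,y')^2+d(x',y)^2-d(x,y)^2-d(x',y')^2.
\]
Integrating the mixed derivative, we find that in $\R\times(S^m,g_0)$
\begin{equation}\label{Q0}
\mathcal Q\le2(A(L)+o(1))\,d(x,x')\,d(y,y')
\end{equation}
whenever $L\le2/3$, $d(x,y)\le L+o(1)$, and $d(x,x'),d(y,y')=o(1)$.

For $g_{\beta_0}$ fix a small $\varsigma>0$. For unit $T$ with $|T-T_0|<\varsigma$ and $L\in[1/2,2/3]$ let $x=\exp_0(-LT/2)$ and $y=\exp_0(LT/2)$. Let $x',y'$ be their translates by $\varsigma s_0e$ in the original coordinates. Then $d(x,x')$ and $d(y,y')$ are $(1+o(1))\varsigma\rho$. By the Jacobi field bounds, the geodesics joining the segments $xx'$ and $yy'$ stay within $C\varsigma\rho$ of the geodesic $xy$. So $s_*=L/2$, and their limit lines are $C\varsigma$-close to $\R T_0$. On that line, convexity and \eqref{lens} give
\[
\langle(\mathrm{Id}-\tfrac L4\mathcal K_{\beta_0})^{-1}e,e\rangle\ge(1-\tfrac L4\mathcal K_{\beta_0}(e,e))^{-1}>A(L).
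\]
For small $\varsigma$ it follows that $\mathcal Q\ge2(A(L)+c_1)\varsigma^2\rho^2$ with a fixed $c_1>0$. A $(1+c\rho^2)$-bilipschitz map changes $\mathcal Q$ by $O(c\rho^2)$. For small $c$ this is incompatible with \eqref{Q0}.

Finally, choose $T$, $L$ and a common height in $[0,1]$ uniformly at random. The Jacobian of $\exp_0$ is $1+o(1)$ on the region used. So, in the original units, each of the four points has density at most $C\ell^{-m}=C\rho^{-2}$. For small $c$, some quadruple avoids the complement of the given set.
\end{proof}

\subsection{The manifolds}
\begin{proof}[Proof of Theorem \ref{sharp}]
Let $C_2$ be a large constant, and define $\rho$ by $\eps=C_2\rho^{n+3}=C_2\rho^2s_0^m$. Put $t_1=1/2$, $t_2=1/2+\eps$. Let $\beta(t)$ increase smoothly from $0$ for $t\le t_1$ to $\beta_0$ for $t\ge t_2$, with $\beta'\lesssim1/\eps$. Write $g(t)=g_{\beta(t)}$.

The endomorphism $\mathsf A=\frac12g^{-1}\partial_tg=\beta'\rho\,k(x/s_0)$ is trace free. On the core the Christoffel symbols are $O(\rho/s_0)$. Since $k$ is divergence free, $|\divr\mathsf A|\lesssim\beta'\rho^2/s_0$. Therefore
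\[
\Sigma:=|\mathsf A|^2+2\Ric_{g(t)}^{-1}(\divr\mathsf A,\divr\mathsf A)\lesssim(\beta'\rho)^2\,1_{\rm core}.
\]

Let $\varphi$ be a radial nonincreasing cutoff equal to $1$ near $\operatorname{supp}k$. Solve $-\Delta_{g_0}u_0=\varphi(x/s_0)-\bar\varphi$ with $u_0(\infty)=0$, where $\bar\varphi\lesssim s_0^m$ is the mean. The solution is radial and nonincreasing in $|x|$, so $u_0\ge0$. On the core $|\nabla u_0|\lesssim s_0$ and $|\nabla^2u_0|\lesssim1$. Hence $-\Delta_{g(t)}u_0\ge\frac12 1_{\rm core}-Cs_0^m$. For $u=C_1(\beta'\rho)^2u_0$ with $C_1$ large, and any $a\in[1/2,2]$, we get
\[
-a^{-2}\Delta_{g(t)}u-\Sigma\ge-\frac{C_3}{C_2\eps}\,1_{[t_1,t_2]},
\]
where $C_3$ is independent of $C_2$.

Extend $a_0=(t-t_1)(t_2-t)/\eps$ from $[t_1,t_2]$ to a smooth compactly supported function with $|a_0|\le C$ and $a_0''\le C$. Put $a=1+C_3a_0/C_2$. For large $C_2$ we have $1/2\le a\le2$ and
\begin{equation}\label{tt}
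-m\,a''/a-a^{-2}\Delta_{g(t)}u-\Sigma\ge-C/C_2>(n-1)H.
\end{equation}

On $M=\R\times S^m$ consider the complete metric
\[
(1+r^2u)^2dt^2+r^2a(t)^2g(t).
\]
Let $\mathbf n$ be the unit normal of the slices. For a unit vector $Y$ tangent to a slice put $\hat Y=raY$. The Riccati, Codazzi and Gauss equations give, as $r\to0$ with $\rho$ fixed,
\begin{align*}
\Ric(\mathbf n,\mathbf n)&=-m\,a''/a-|\mathsf A|^2-a^{-2}\Delta_{g(t)}u+O(r^2),\\
\Ric(\mathbf n,Y)&=(ra)^{-1}\divr\mathsf A(\hat Y)+O(r),\\
\Ric(Y,Y)&=(ra)^{-2}\Ric_{g(t)}(\hat Y,\hat Y)+O(1).
\end{align*}
The errors are uniform, because the metric is a product outside a compact set. Half of the positive term in the last line absorbs the $O(1)$. Completing the square with the other half and using \eqref{tt} gives $\Ric\ge(n-1)H$ for all small $r$.

Since $u\ge0$, the function $t$ is $1$-Lipschitz. Since $u(t,\infty)=0$, the curve $\gamma(t)=(t,\infty)$ is therefore a unit speed minimizing geodesic. As $r\to0$, the manifold rescaled by $1/r$ converges smoothly to $\R\times(S^m,g_0)$ at $\gamma(t_1)$, and to $\R\times(S^m,g_{\beta_0})$ at $\gamma(t_2)$. In the second limit, the ball of radius $3$ contains $[0,1]\times S^m$ and has bounded volume. Because $\rho^2=(\eps/C_2)^{2/(n+3)}$, Lemma \ref{four} proves the theorem for the balls of radius $3r$, for all small $r$.
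\end{proof}

\small
\begin{thebibliography}{BDS22}
\bibitem[BL06]{BL} D. Bakry and M. Ledoux, \emph{A logarithmic Sobolev form of the Li--Yau parabolic inequality}, Rev. Mat. Iberoam. 22 (2006).
\bibitem[BDS22]{BDS} E. Bru\`e, Q. Deng and D. Semola, \emph{Improved regularity estimates for Lagrangian flows on RCD spaces}, Nonlinear Anal. 214 (2022); arXiv:2104.03744.
\bibitem[CC96]{CC} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem[CN12]{CN} T. H. Colding and A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).
\bibitem[CN13]{CN2} T. H. Colding and A. Naber, \emph{Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications}, Geom. Funct. Anal. 23 (2013).
\bibitem[Da97]{Da} E. B. Davies, \emph{Non-Gaussian aspects of heat kernel behaviour}, J. London Math. Soc. 55 (1997).
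\bibitem[De25]{De} Q. Deng, \emph{H\"older continuity of tangent cones in RCD$(K,N)$ spaces and applications to non-branching}, Geom. Topol. 29 (2025); arXiv:2009.07956.
\bibitem[Dr83]{Dr} S. W. Drury, \emph{$L^p$ estimates for the X-ray transform}, Illinois J. Math. 27 (1983).
\bibitem[JLZ16]{JLZ} R. Jiang, H. Li and H. Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. 44 (2016).
\bibitem[KL18]{KL} V. Kapovitch and N. Li, \emph{On dimensions of tangent cones in limit spaces with lower Ricci curvature bounds}, J. Reine Angew. Math. 742 (2018); arXiv:1506.02949.
\bibitem[KW11]{KW} V. Kapovitch and B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.
\bibitem[Ku15]{Ku} K. Kuwada, \emph{Space-time Wasserstein controls and Bakry--Ledoux type gradient estimates}, Calc. Var. Partial Differential Equations 54 (2015); arXiv:1308.5471.
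\end{thebibliography}
\end{document}
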